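\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsfonts,a4}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eig}[thm]{Properties}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\GL}{{\rm GL}}
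\newcommand{\SL}{{\rm SL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\End}{{\rm End}}
\newcommand{\vol}{{\rm vol}}

\begin{document}

\title[Sections of Shimura curves]{Grothendieck's section conjecture for Shimura curves of large level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\parindent0cm
\parskip5pt

\begin{abstract}
We show Grothendieck's section conjecture, over an arbitrary number field, for the congruence coverings of large genus of a compact Shimura curve without elliptic points. The recently announced $p$-adic section conjecture is used only to know that every section is locally geometric.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth projective geometrically connected curve of genus $\ge 2$ over a number field $k$, with absolute Galois group $G_k$. A section $s$ of $\pi_1(X)\to G_k$ defines a $k$-form $X_s$ of the universal covering. Esnault and Hai \cite{EH} study this form by means of fibre functors. They recover Tamagawa's theorem that it has at most one rational point, and for affine curves they describe the packets of sections at infinity. Grothendieck's section conjecture \cite{Gr} asserts that the rational point exists. This is the part which \cite{EH} leaves open, and it is our subject.

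A proof of the analogous statement over $p$-adic fields appears in the recent preprint \cite{OA}. By this result every section over $k$ is a Selmer section, that is, it comes from a point over each non-archimedean completion. The passage from these local points to a global one is known in few cases where points exist. By Stoll's work \cite[Theorem~8.6]{Sto} it can be made if $X$ maps non-trivially to an abelian variety with finite Mordell--Weil group and without divisible elements in its Tate--Shafarevich group. This gives the conjecture for $X_0(N)$ and $X_1(N)$ over $\Q$ \cite{OA}. The Fermat curves over $\Q$ are treated by Steklov \cite{Ste1} and Zhou \cite{Zh}.

We prove the following (Theorem \ref{thm:main}). {\it Let $M$ be a compact Shimura curve without elliptic points, attached to a quaternion algebra over a totally real field $F$, and let $k$ be any finite extension of $F$. There is a constant $C$ such that the section conjecture holds over $k$ for every Shimura curve of genus $>C$ in the tower above $M$.} The sections of these curves all come from CM points. The conjecture, with its packets, then also holds for every curve over $k$, projective or not, which dominates one of them.

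There is no condition on the signature of $k$, and none on Mordell--Weil or Tate--Shafarevich groups. For instance the theorem applies over $\Q(\sqrt{-11})$ to $X_0^{26}(p)$ for all large primes $p$. If $p$ splits in this field, the curve has rational points, and every factor of its Jacobian has odd functional equation. Another consequence is that every hyperelliptic curve has, over every sufficiently large number field, an \'etale covering which has rational points and satisfies the conjecture.

A Selmer section of a Shimura curve carries a compatible system of Galois representations, as if it were an abelian variety. The use of such systems goes back to Helm--Voloch \cite{HV}, Hoshi \cite{Ho} and Stix \cite{Sti2}; see also \cite{PVZ}, \cite{BG}. Betts and Stix \cite{BS}, following \cite{LV}, apply Faltings' finiteness lemma to them. Steklov \cite{Ste2} compares the local points of a section with a CM point by means of Tate's theorem over finite fields. We borrow all these ideas.

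Over a general number field no modularity theorem is available to turn the system into an abelian variety. So we may not even assume that it is semisimple, and this is the main difficulty. We resolve it by moving the section with Hecke correspondences at more and more primes and passing to a limit. This resembles the isogeny argument of Tate and Faltings, with the compactness of the space of sections in place of the finiteness of an isogeny class.

In section \ref{sec:g} we recall the conjecture and the compactness property. In section \ref{sec:c} we give a criterion for the existence of the rational point. In section \ref{sec:r} we attach representations to sections and divide the sections into special and general ones. In section \ref{sec:s} we show that special sections come from CM points. In section \ref{sec:o} we show that general sections have uniformly large image. The main theorem follows in section \ref{sec:m}, and section \ref{sec:e} contains the examples.

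The conjecture for arbitrary curves remains open, and so does the case of Shimura curves of small level. The preprint \cite{OA} is used only in section \ref{sec:m}, to pass from Selmer sections to all sections. What we prove about Selmer sections does not depend on it.

\section{The section conjecture and the local points}\label{sec:g}

Number fields are subfields of $\C$. Curves are smooth and geometrically connected, except that Shimura curves may have several components. Places $v$ are always finite, $\F_v$ is the residue field, and $\Fr_v$ is an arithmetic Frobenius element.

Let $U$ be a hyperbolic curve over a number field $k$, with smooth compactification $X$. Let $s$ be a continuous section of $\pi_1(U)\to G_k$. A {\it neighbourhood} of $s$ is the finite \'etale covering defined by an open subgroup containing $s(G_k)$. It is a curve over $k$ to which $s$ lifts. We denote by $U_s$ the pro-system of the neighbourhoods, and by $X(U_s)$ the pro-system of their compactifications. The $k$-points of $X(U_s)$ are the fixed points of $s(G_k)$ in the compactified universal covering. The section is {\it geometric}, that is, conjugate to the section of a point of $U(k)$, if and only if $U_s(k)\neq\emptyset$.

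\begin{conj}[Grothendieck]\label{conj:SC}
For every section $s$ one has $X(U_s)(k)\ne\emptyset$.
\end{conj}

By \cite[Sections~5 and 6]{EH}, this statement implies the whole of the section conjecture for $U$. The conjugacy classes of sections then form the disjoint union of $U(k)$ and of the packets $\sP_x$, $x\in (X\setminus U)(k)$.

From now on $X$ is projective of genus $\ge2$, with Jacobian $J$.

\begin{defn}
A section $s$ of $X$ is a {\it Selmer section} if for every place $v$ its restriction to $G_{k_v}$ comes from a point $x_v\in X(k_v)$.
\end{defn}

The point $x_v$ is unique, since the Kummer map $J(k_v)\to H^1(k_v,\hat TJ)$ is injective. Here $\hat TJ=\prod_\ell T_\ell J$. Selmer sections remain Selmer sections under finite extension of $k$, under non-constant morphisms, and under lifting to a neighbourhood.

\begin{thm}[{\cite[Theorem~1.1]{OA}}]\label{thm:local}
Every section of a projective curve of genus $\ge 2$ over a finite extension of $\Q_p$ is geometric. In particular every section of $X$ is a Selmer section.
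\end{thm}

The next lemma is well known (compare \cite{Sti1}).

\begin{lem}\label{lem:compact}
\begin{itemize}
\item[(a)] Let $Y\to X$ be a finite \'etale covering. There is a finite extension $k'/k$ such that $s(G_{k'})$ acts trivially on the geometric fibre of $Y$ for every Selmer section $s$.
\item[(b)] Every sequence of Selmer sections $G_k\to\pi_1(X)$ has a subsequence which converges uniformly to a Selmer section.
\end{itemize}
\end{lem}
\begin{proof}
(a) Outside a finite set $S$ of places, $Y\to X$ extends to a finite \'etale covering of a proper model of $X$. Let $G_k$ act on the fibre through $s$. As a $G_{k_v}$-set this is the fibre above $x_v$, so it is unramified for $v\notin S$. Its cardinality is fixed, and the theorem of Hermite--Minkowski applies.

(b) By (a), the Selmer sections induce only finitely many homomorphisms from $G_k$ to any given finite quotient of $\pi_1(X)$. A diagonal argument gives a subsequence $s_i$ which converges uniformly to a section $s$. A neighbourhood $Y$ of $s$ is a neighbourhood of $s_i$ for large $i$, so the compact space $Y(k_v)$ is not empty. Hence $X_s(k_v)\ne\emptyset$ for every $v$.
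\end{proof}

We shall use several times the following remark. It holds because a pronilpotent group is the product of its Sylow subgroups.

\begin{rmk}\label{rmk:product}
Consider a finite product of virtually pro-$\ell$ groups, for distinct primes $\ell$. Then a closed subgroup is open in the product of its projections.
\end{rmk}

\section{A criterion for the existence of the fixed point}\label{sec:c}

Let $s$ be a Selmer section of $X$ and let $Z\subset X$ be a finite closed subscheme. We say that $s$ {\it meets $Z$ at $v$} if the reduction of $x_v$ lies in the closure of $Z$. This refers to a proper model of $X$, whose choice matters only at finitely many places.

\begin{prop}\label{prop:crit}
Let $\theta=(\theta_1,\dots,\theta_m)$, $m\ge0$, where $\theta_i$ is a continuous representation of $G_k$ by upper triangular $2\times2$ matrices over a finite extension of some $\Q_{\ell_i}$. Assume that for almost all $v$, each $\theta_i$ is unramified at $v$ and the ratio of the diagonal entries of $\theta_i(\Fr_v)$ is an algebraic number whose conjugates all have absolute value $1$.

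Let $\Omega$ be an open subset of $\theta(G_k)$, stable under conjugation, whose closure contains $1$. Assume that, apart from a set of density $0$, the section $s$ meets $Z$ at all $v$ with $\theta(\Fr_v)\in\Omega$. Then $s$ is geometric.
\end{prop}

The case $m=0$ is essentially due to Stoll \cite[Theorem~8.2]{Sto}. The proposition can also be deduced from Porowski's theorem on sets of strongly positive density \cite[Theorem~1.5]{Po}. We give a direct proof, which adds a weight argument to Stoll's method.

\begin{proof}
It suffices to find $x\in X(k)$ with $x_v=x$ for all $v$. Indeed, the assumptions pass to every neighbourhood of $s$, with $Z$ replaced by its inverse image. The points so obtained are compatible, since the local points are, and they define a $k$-point of $X_s$.

The assumptions also pass to a finite Galois extension $k'/k$, because the places of degree one over $k$ have density one. If $x\in X(k')$ equals all the local points, then it is fixed by all decomposition groups, so $x\in X(k)$. We may thus assume that $Z$ is a finite subset of $X(k)$.

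For $z\in Z$, the image of $s$ under the map $X\to J$, $y\mapsto y-z$, is a class $c_z\in H^1(k,\hat TJ)$. Its localization at $v$ is the Kummer class of $x_v-z$. The torsion subgroup of $H^1(k,T_\ell J)$ is $J(k)[\ell^\infty]$. So if, for some $z$, all the $\ell$-components of $c_z$ are torsion, then $c_z$ is the Kummer class of a torsion point $t\in J(k)$. Then $x_v-z=t$ for all $v$, and we are done.

Assume on the contrary that for each $z$ there is a prime $p_z$ such that $c_z$ is non-zero in $H^1(k,V_{p_z}J)$. Let $H$ be the kernel of the action of $G_k$ on $\prod_zT_{p_z}J$. The image of $G_k$ in $\GL(V_pJ)$ contains an open group of homotheties \cite{Bo}. By Remark \ref{rmk:product}, some central element of $G_k/H$ acts on each $V_{p_z}J$ by a scalar $\ne1$. Hence $H^1(G_k/H,V_{p_z}J)=0$, and $c_z$ restricts to a non-zero $G_k$-equivariant homomorphism
$$\gamma_z:H\to T_{p_z}J.$$
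The kernels of the $\gamma_z$ are closed of infinite index, so they have Haar measure zero in $H$. Choose $h_0\in H$ outside all of them.

Let $\varphi$ be a Frobenius element at a place $w$ outside all the finite exceptional sets and not above any $p_z$. Let $u_i$ be the ratio of the first to the second diagonal entry of $\theta_i(\varphi)$. Let $f=\sum f_jT^j\in\Z[T]$ be the product of the minimal polynomials of the $u_i$. Set
$$h_1=\varphi h_0\varphi^{-1}h_0^{-1},\qquad h=\prod_j(\varphi^jh_1\varphi^{-j})^{f_j}\in H.$$
The matrix $\theta_i(h_1)$ is unipotent, and conjugation by $\theta_i(\varphi)$ multiplies its upper right entry by $u_i$. The eigenvalues of $\varphi$ on $V_{p_z}J$ have absolute value $|\F_w|^{1/2}$, while the roots of $f$ have absolute value $1$. Therefore
\begin{equation}\label{eq:h}
\theta(h)=1,\qquad \gamma_z(h)=f(\varphi)(\varphi-1)\gamma_z(h_0)\neq0\quad\text{for all }z\in Z.
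\end{equation}

Choose a product $n$ of powers of the $p_z$ such that every $\gamma_z(h)$ is non-zero modulo $n$. Choose cocycles representing the $c_z$ modulo $n$. Let $H'$ be an open normal subgroup of $G_k$ which acts trivially on $J[n]$ and on which these cocycles vanish. The group $\theta(H')$ is open in $\theta(G_k)$, so it meets $\Omega$. By \eqref{eq:h}, the open set $hH'\cap\theta^{-1}(\Omega)$ is not empty.

By Chebotarev's theorem, this set contains a Frobenius element at $v$ for a set of places $v$ of positive density. Such an element acts trivially on $J[n]$, and each of our cocycles is non-zero on it. Thus $x_v-z\notin nJ(k_v)$ for all $z\in Z$. If $v\nmid n$ is a place of good reduction, the kernel of $J(k_v)\to J(\F_v)$ is $n$-divisible. So $s$ does not meet $Z$ at $v$, contrary to the assumption.
\end{proof}

\begin{cor}\label{cor:descent}
A Selmer section is geometric if it becomes geometric over a finite extension, or if its image under a non-constant morphism to a curve of genus $\ge2$ is geometric.
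\end{cor}
\begin{proof}
In both cases all the $x_v$ lie in one finite subscheme. Take $m=0$.
\end{proof}

\section{The Galois representation of a section}\label{sec:r}

Let $F\subset\R$ be a totally real number field. Let $B$ be a quaternion division algebra over $F$, split at the given real place and ramified at the other real places. We write $\hat B=B\otimes_\Q\A_f$, and $B^1$, $\hat B^1$ for the groups of elements of reduced norm one. For a prime $\fl$ of $F$ we write $B_\fl$, $\sO_\fl$ and $\F_\fl$ for the completion of $B$, the local integers and the residue field.

The Shimura curves of $B$ carry no natural abelian scheme if $F\ne\Q$. As usual we first work with unitary curves (see \cite[Sections~4--6]{De1}, \cite{Ca}, \cite[Sections~5 and 8]{Ko}).

Choose a totally imaginary quadratic extension $L\subset B$ of $F$ and a maximal order $\sO_B\supset\sO_L$. Let $V$ be $B$, viewed as a right $L$-vector space. The reduced norm is a hermitian form on $V$. It has signature $(1,1)$ at the given real place and is definite at the others. Its similitudes are the maps
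\begin{equation}\label{eq:sim}
(b,a):x\mapsto bxa,\qquad b\in B^\times,\ a\in L^\times,
\end{equation}
and the same description holds over each $F_\fl$. Let $G'$ be the $\Q$-group of similitudes with rational multiplier. Its derived group is $B^1$ and its adjoint group is $B^\times/F^\times$. It belongs to a Shimura datum of PEL type. We fix a connected component $\fh$ of the hermitian domain, which is one of the two half planes in $\C\setminus\R$.

Fix a multiple $N$ of $12$. Let $K'\subset G'(\A_f)$ be the group of elements which stabilize $\hat\sO_B=\sO_B\otimes\hat\Z$ and act trivially modulo $N$. The Shimura curve $M'$ of level $K'$ is projective, since $V$ is anisotropic, and its components have genus $\ge2$. The group $G'(\A_f)$ acts on the tower of all levels, which is a pro-\'etale $K'$-torsor over $M'$.

The curve $M'$ carries a polarized abelian scheme $A$ with an action of $\sO_L$, and the Rosati involution preserves $L$. The Tate module $\hat TA$ is the local system attached to the $K'$-module $\hat\sO_B$. For an embedding $\iota:L\to\C$, the $\iota$-part of the first homology of a complex fibre has dimension two. It contains both Hodge types if and only if $\iota$ extends $F\subset\R$.

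Until the end of section \ref{sec:o}, the number field $k$ contains the reflex field, hence $F$, and all components of $M'_k$ are geometrically connected. We let $X$ be one of these components. We fix a finite set $S$ of places outside which $X$ has a smooth proper model $\sX$ to which $A$ extends with its structures.

The torsor gives a homomorphism $\pi_1(X)\to K'$. So a section $s$ defines
$$\rho_s:G_k\to K',$$
up to conjugation in $K'$. We write $\rho_\ell$ for its $\ell$-component. For a prime $\lambda\mid\ell$ of $L$, we write $\rho_\lambda$ for the resulting representation on the free $\sO_{L,\lambda}$-module $T_\lambda=\sO_B\otimes_{\sO_L}\sO_{L,\lambda}$ of rank two. Words such as semisimple refer to $T_\lambda\otimes\Q$. We write $r_\fl:G_k\to B_\fl^\times/F_\fl^\times$ for the image in the adjoint group. For $\lambda\mid\fl$ this is the projectivization of $\rho_\lambda$.

\begin{eig}\label{eig}
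Let $s$ be a Selmer section. The restriction of $\rho_s$ to $G_{k_v}$ is the Tate module of the abelian variety $A_{x_v}$ over $k_v$. This has the following consequences.
\begin{itemize}
\item[(a)] If $v\notin S$ and $v\nmid\ell$, then $\rho_\lambda$ is unramified at $v$. The characteristic polynomial $P_v$ of $\rho_\lambda(\Fr_v)$ lies in $\sO_L[T]$ and does not depend on $\lambda$. All conjugates of its roots have absolute value $|\F_v|^{1/2}$.
\item[(b)] At every $v\nmid\ell$ the inertia group acts unipotently. Indeed the $12$-torsion of $A_{x_v}$ is rational, so Raynaud's criterion gives semistable reduction.
\item[(c)] Let $v\mid \ell$, $v\notin S$, with $\ell$ unramified in $k$. Every character of the inertia group which occurs in $T_\lambda\otimes\bar\F_\ell$ is a product of the fundamental characters of one level, with exponents $0$ or $1$ \cite[Corollaire~3.4.4]{Ra}.
\item[(d)] Let $v\mid\ell$, and let $\C_v$ be the completed algebraic closure of $k_v$. Then $\rho_\ell$ is Hodge--Tate at $v$. Its Hodge--Tate cocharacter takes values in the Zariski closure of $\rho_\ell(G_k)$ \cite{Se3}. It is non-scalar on $V\otimes_{L,\iota}\C_v$ if and only if $\iota:L\to\C_v$ extends $F\subset k\subset\C_v$.
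\end{itemize}
\end{eig}

\begin{lem}\label{lem:dich}
For a Selmer section $s$, exactly one of the following holds.
\begin{itemize}
\item[(i)] For every $\lambda$, the Zariski closure of $\rho_\lambda(G_k)$ in $\GL_{2,L_\lambda}$ contains $\SL_2$.
\item[(ii)] Over some finite extension of $k$, every $\rho_\lambda$ is triangularizable over $\bar L_\lambda$, and the ratio of its two diagonal characters has infinite order.
\end{itemize}
\end{lem}
\begin{proof}
Assume that (i) fails at one $\lambda$. The identity component of the Zariski closure is then solvable, so $\rho_\lambda$ is triangularizable over a finite extension. Its diagonal characters are Hodge--Tate. Hence they come from algebraic Hecke characters $\chi,\chi'$ \cite[Chapter~III]{Se1}, and $P_v=(T-\chi(v))(T-\chi'(v))$ for almost all places of this extension. By the theorems of Chebotarev and Brauer--Nesbitt, the semisimplification of every other $\rho_\lambda$ is a sum of two characters as well. Their ratio has infinite order by (d), applied to a place $v$ above the prime of $F$ below $\lambda$.
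\end{proof}

\begin{defn}
The section is {\it general} in case (i) and {\it special} in case (ii).
\end{defn}

\begin{lem}\label{lem:hecke}
Let $s$ be a Selmer section of $X$, and let $g\in G'(\A_f)$ be such that $g^{-1}\rho_sg$ takes values in $K'$. Then $g^{-1}\rho_sg$ is the representation of a Selmer section of some component of $M'_k$.
\end{lem}
\begin{proof}
In the fibre of the tower there is a point $\xi$ with $s(\sigma)\xi=\xi\rho_s(\sigma)$ for all $\sigma\in G_k$. Its image at level $K'\cap gK'g^{-1}$ is fixed by $s(G_k)$. So it defines a lifting of $s$ to a component of that level. Translation by $g$ maps this component to $M'_k$. The image of the lifted section is a Selmer section, and it acts on $\xi g$ through $g^{-1}\rho_sg$.
\end{proof}

\section{Special sections and Hecke correspondences}\label{sec:s}

In this section we prove

\begin{thm}\label{thm:special}
Every special Selmer section of $X$ comes from a $k$-rational CM point.
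\end{thm}

We begin with the case where semisimplicity fails at only finitely many primes.

\begin{prop}\label{prop:almost}
Let $s$ be a special Selmer section such that $\rho_\ell$ is semisimple for almost all $\ell$. Then $s$ is geometric.
\end{prop}
\begin{proof}
By Corollary \ref{cor:descent} we may assume that Lemma \ref{lem:dich}(ii) holds over $k$ itself. We shall bound the endomorphism ring of the reduction of $A_{x_v}$ for enough places $v$.

Choose $w\notin S$ such that $P_w$ is separable. Let $\Sigma$ be a finite set of prime numbers which contains the residue characteristic of $w$, the primes below the discriminant of $P_w$, and the $\ell$ for which $\rho_\ell$ is not semisimple. If $\lambda$ is not above $\Sigma$, then $\rho_\lambda(G_k)$ is abelian. So it commutes with
$$R_\lambda=\sO_{L,\lambda}[\rho_\lambda(\Fr_w)]\subset\End(T_\lambda),$$
which is an \'etale $\sO_{L,\lambda}$-algebra of rank two.

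Now let $\lambda$ lie above $\Sigma$. For $\sigma\in\End(T_\lambda)$ with distinct eigenvalues, let $d(\sigma)$ be the valuation of the discriminant of the commutant of $\sigma$ in $\End(T_\lambda)$. Write $\sigma=a+\varpi^e\tau$, where $a$ is a scalar, $\varpi$ is a uniformizer and $\tau$ is not scalar modulo $\lambda$. The commutant is $\sO_{L,\lambda}[\tau]$. So $d(\sigma)$ is the valuation of the discriminant of the characteristic polynomial of $\sigma$, minus $2e$. In particular $d$ is locally constant and invariant under conjugation.

Let $\theta$ be the product of the $\rho_\lambda$ for $\lambda$ above $\Sigma$. For each of them, the elements of $G_k$ whose ratio of eigenvalues is a root of unity form a closed subgroup of infinite index. Choose $\sigma_0\in G_k$ outside these subgroups. Let $\Omega\subset\theta(G_k)$ be the set of $(\sigma_\lambda)$ such that each $\sigma_\lambda$ has distinct eigenvalues and $d(\sigma_\lambda)=d(\rho_\lambda(\sigma_0))$. It is open and stable under conjugation. It contains all positive powers of $\theta(\sigma_0)$, since they have the same commutant. Hence its closure contains $1$. By Properties \ref{eig}(a), $\theta$ satisfies the assumption of Proposition \ref{prop:crit}.

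Let $v\notin S$ have residue characteristic $p\notin\Sigma$, and assume $\theta(\Fr_v)\in\Omega$. Let $\bar A$ over $\F_v$ be the reduction of $A_{x_v}$, and let $R=\End_{\sO_L}(\bar A)$. By Tate's theorem \cite{Ta1}, for $\lambda\nmid p$ the ring $R\otimes_{\sO_L}\sO_{L,\lambda}$ is the commutant of $\rho_\lambda(\Fr_v)$. As $P_v$ is separable, $R$ is an order in the \'etale $L$-algebra $L[T]/(P_v)$. We determine its discriminant over $\sO_L$.
\begin{itemize}
\item[--] If $\lambda$ is above $\Sigma$, its valuation is $d(\rho_\lambda(\sigma_0))$.
\item[--] If $\lambda$ is not above $\Sigma\cup\{p\}$, then $R\otimes\sO_{L,\lambda}$ contains $R_\lambda$, so the valuation is $0$.
\item[--] If $\lambda\mid p$, then $R_\lambda$ commutes with $G_{k_v}$. By \cite[Theorem~4]{Ta2} it acts on the $\lambda$-part of the $p$-divisible group of the abelian scheme extending $A_{x_v}$. It therefore acts faithfully on $\bar A[\lambda^\infty]$. Since $\End(\bar A)\otimes\Z_p=\End(\bar A[p^\infty])$ \cite{WM}, the ring $R\otimes\sO_{L,\lambda}$ again contains $R_\lambda$, and the valuation is $0$.
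\end{itemize}
So the discriminant does not depend on $v$. By Hermite--Minkowski, $R$ belongs to a finite set of isomorphism classes of $\sO_L$-algebras. The Rosati involution $\dagger$ preserves $R\otimes\Q$ and is positive, so it is the complex conjugation of this algebra. Hence there is a constant $c$, independent of $v$, such that some $e\in R\setminus\sO_L$ satisfies ${\rm Tr}(ee^\dagger)\le c$.

The $\sO_L$-linear endomorphisms $e$ of the fibres of $A$ with ${\rm Tr}(ee^\dagger)\le c$ are represented by a finite unramified $\sX$-scheme. Those which lie in $\sO_L$ form an open and closed subscheme. Let $\sZ\subset\sX$ be the image of the complement, a closed subset. The geometric monodromy of $A$ is Zariski dense in $B^1$. So the geometric generic fibre has no $\sO_L$-linear endomorphisms other than $\sO_L$, and $\sZ\ne\sX$. Outside finitely many fibres, $\sZ$ is therefore the closure of a finite subscheme $Z\subset X$.

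We have shown that $s$ meets $Z$ at almost all $v$ with $\theta(\Fr_v)\in\Omega$. We conclude by Proposition \ref{prop:crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:special}]
We may again assume that Lemma \ref{lem:dich}(ii) holds over $k$. Fix a prime number $\ell_0$. We show that $\rho_{\ell_0}$ is semisimple.

Let $\Sigma$ consist of $\ell_0$, the prime factors of $N$, and the prime numbers below the ramified primes of $B$. Let $\fl$ be a prime of $F$ not above $\Sigma$, so that $\sO_B\otimes\sO_\fl\cong M_2(\sO_\fl)$. If a similitude $(b,a)$ as in \eqref{eq:sim} stabilizes this lattice, then $b$ normalizes its left order $M_2(\sO_\fl)$. Moving a scalar from $b$ to $a$, we may take $b\in\GL_2(\sO_\fl)$, and then $a$ is a unit.

Call $\fl$ {\it bad} if $\rho_\lambda$ is not semisimple for some $\lambda\mid\fl$. This means that $r_\fl(G_k)$ has exactly one fixed point in $\P^1(\bar F_\fl)$. That point is then rational over $F_\fl$. So we can choose the isomorphism with $M_2(\sO_\fl)$ in such a way that all the $b$ which occur in $\rho_s(G_k)$ are upper triangular. With a uniformizer $\varpi$ of $F_\fl$, set
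$$g_\fl=\begin{pmatrix}\varpi^{-1}&0\\0&\varpi\end{pmatrix}\in B^1_\fl,\qquad\text{so that}\quad
g_\fl^{-n}\begin{pmatrix}\alpha&\beta\\0&\delta\end{pmatrix}g_\fl^{n}=\begin{pmatrix}\alpha&\varpi^{2n}\beta\\0&\delta\end{pmatrix}.$$
Let $g_n\in\hat B^1\subset G'(\A_f)$ be the product of the $g_\fl^n$ over the bad primes $\fl$ of norm $\le n$ which are not above $\Sigma$.

The representations $g_n^{-1}\rho_sg_n$ take values in $K'$. They converge to a representation $\rho'$ which agrees with $\rho_s$ at the primes of $\Sigma$ and is semisimple at all other primes. By Lemma \ref{lem:hecke} they are the representations of Selmer sections $s_n$. After passing to a subsequence, the $s_n$ are sections of one component. By Lemma \ref{lem:compact}(b) we may assume that they converge to a Selmer section $s'$. Since $K'$ is compact, $\rho_{s'}$ is conjugate to $\rho'$.

Thus $s'$ is special, and Proposition \ref{prop:almost} applies to it. So $s'$ comes from a rational point $x'$, and $\rho_{\ell_0}=\rho'_{\ell_0}$ is the Tate module of the abelian variety $A_{x'}$ over $k$. It is semisimple by Faltings' theorem \cite{Fa}.

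As $\ell_0$ was arbitrary, Proposition \ref{prop:almost} now applies to $s$ itself. So $s$ comes from a point $x\in X(k)$. The Galois action on the Tate modules of $A_x$ is abelian, so $A_x$ has complex multiplication, again by \cite{Fa}.
\end{proof}

\begin{rmk}
The Hecke correspondences are needed because the proof of Proposition \ref{prop:almost} imposes a condition on $\Fr_v$ at each prime where semisimplicity fails. Chebotarev's theorem does not produce places which satisfy infinitely many such conditions.
\end{rmk}

\section{The image of a general section}\label{sec:o}

For a section $s$, let $D_s\subset\hat B^1$ be the closed commutator subgroup of $\rho_s(G_k)$, and let $D_{s,\ell}$ be its projection to $(B\otimes\Q_\ell)^1$. It depends only on the $r_\fl$, because the commutator map factors through the adjoint group. We fix a Haar measure on $\hat B^1$. It is invariant under conjugation by $\hat B^\times$.

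\begin{thm}\label{thm:general}
There is $\delta>0$, depending only on $X$ and $k$, such that $\vol(D_s)\ge\delta$ for every general Selmer section $s$ of $X$.
\end{thm}

We first show that $D_s$ is open. For a rational point this is the open image theorem, and we follow the arguments of Serre \cite{Se1}, \cite{Se2} and Ribet \cite{Ri1}, \cite{Ri3}. We give the details, since we may use only Properties \ref{eig}. In the next four lemmas $s$ is a fixed general Selmer section.

\begin{lem}\label{lem:ladic}
For every $\ell$, the image of $G_k$ in $\prod_{\fl\mid\ell}B_\fl^\times/F_\fl^\times$ is open. Consequently $D_{s,\ell}$ is open in $(B\otimes\Q_\ell)^1$.
\end{lem}
\begin{proof}
View the target as a semisimple group over $\Q_\ell$, and let $H$ be the Zariski closure of the image. Fix $\fl$ and a place $v$ above it. Over $\C_v$ the target is a product of copies of $\PGL_2$, indexed by the embeddings of $F$, and $H$ maps onto each of them. By Properties \ref{eig}(d), $H$ has non-trivial intersection with the factor indexed by $F\subset\C_v$. This intersection is normal in the factor, so it is the whole factor. As $H$ is defined over $\Q_\ell$, it contains all the factors which belong to $\fl$. So the image is Zariski dense. Finally, a compact Zariski dense subgroup of a semisimple group over $\Q_\ell$ is open.
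\end{proof}

\begin{lem}\label{lem:irr}
Let $k'/k$ be finite. For almost all $\lambda$, the $G_{k'}$-module $T_\lambda\otimes\bar\F_\ell$ is irreducible.
\end{lem}
\begin{proof}
We may assume $k'=k$. Let $E$ be the Galois closure of $kL$ over $\Q$. Choose a prime number $\ell_0$ which splits completely in $E$ and above which $B$ is split, and embed $E$ in $\Q_{\ell_0}$. By Lemma \ref{lem:ladic} and Chebotarev's theorem, there is a place $w\notin S$ such that $P_w$ is irreducible over $\Q_{\ell_0}$ and the ratio of its roots is not a root of unity. Then no positive power of a root of $P_w$ lies in $E$. Choose $h\ge1$ such that the ideal $w^h$ has a totally positive generator $\alpha$.

Let $\ell$ be large, and suppose that a character $\psi$ of $G_k$ occurs in $T_\lambda\otimes\bar\F_\ell$. By Properties \ref{eig}(b), it is unramified outside $\ell$. Its restriction to the inertia group at $v\mid\ell$ is equal to its own $|\F_v|$-th power. So in (c) we may take the level to be the degree of $\F_v$. By local class field theory, the fundamental characters of this level correspond, up to inversion, to the embeddings of $\F_v$ in $\bar\F_\ell$ \cite[Section~1]{Se2}. The reciprocity law, applied to $\alpha$, now gives
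$$\pi^h\equiv\prod_{\sigma:k\to E}\sigma(\alpha)^{m_\sigma},\qquad |m_\sigma|\le1,$$
modulo a prime above $\ell$, where $\pi$ is a root of $P_w$. The difference of the two sides belongs to a fixed finite set of non-zero algebraic numbers. This bounds $\ell$.
\end{proof}

\begin{lem}\label{lem:large}
For almost all $\ell$ one has $D_{s,\ell}=(\sO_B\otimes\Z_\ell)^1\cong\prod_{\fl\mid\ell}\SL_2(\sO_\fl)$.
\end{lem}
\begin{proof}
Let $u_v$ be the ratio of the roots of $P_v$, and let $t_v=u_v+2+u_v^{-1}\in L$. In $L\otimes\Q_\ell$, the number $t_v$ is the invariant ${\rm tr}^2/\det$ of $(r_\fl(\Fr_v))_{\fl\mid\ell}$. Hence $t_v\in F$. By Lemma \ref{lem:ladic} and Chebotarev's theorem, we can choose $w$ such that $t_w$ generates $F$ over $\Q$ and $u_w$ is not a root of unity. We take $\ell$ large. In particular, $t_w$ generates the $\F_\ell$-algebra $\sO_F/\ell$, and $u_w$ has order $>5$ modulo every prime above $\ell$.

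Consider the reduction $\bar r_\fl:G_k\to\PGL_2(\F_\fl)$. Its image contains an element of order $>5$. By Lemma \ref{lem:irr} it has no fixed point in $\P^1(\bar\F_\ell)$. By Dickson's classification, it is either dihedral of order prime to $\ell$, or conjugate to $\PSL_2(\F')$ or $\PGL_2(\F')$ for a finite field $\F'$.

Suppose that it is dihedral, and let $\varepsilon$ be the quadratic character defined by the cyclic subgroup of index two. By Properties \ref{eig}(b), $\varepsilon$ is unramified outside $\ell$. At $v\mid\ell$ the image of inertia is cyclic. By (c) it is isomorphic to the image of $\omega^m$, where $\omega$ is a fundamental character of some level $f$ and
$$|m|\le1+\ell+\dots+\ell^{f-1}<(\ell^f-1)/2.$$
So it does not have order two, and it lies in the cyclic subgroup of index two. Thus $\varepsilon$ is unramified at all finite places. Then $T_\lambda\otimes\bar\F_\ell$ is reducible over the narrow Hilbert class field of $k$. By Lemma \ref{lem:irr} this is impossible for large $\ell$.

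In the remaining case $\F'$ contains $t_w$ modulo $\fl$, hence contains $\F_\fl$. Comparing orders, we see that the image of $\bar r_\fl$ contains $\PSL_2(\F_\fl)$. So $D_s$ maps onto each $\PSL_2(\F_\fl)$.

Suppose that $D_s$ does not map onto $\PSL_2(\F_\fl)\times\PSL_2(\F_{\fl'})$, for two primes $\fl\ne\fl'$ above $\ell$. Its image is then the graph of an isomorphism. After a conjugation, this isomorphism is induced by a field isomorphism $j:\F_\fl\to\F_{\fl'}$. The homomorphisms $j\circ\bar r_\fl$ and $\bar r_{\fl'}$ agree on the commutator subgroup of $G_k$, whose image has trivial centralizer. So they agree on $G_k$. Hence $j$ maps $t_w\bmod\fl$ to $t_w\bmod\fl'$, which is impossible as $t_w$ generates $\F_\fl\times\F_{\fl'}$.

A subgroup of a finite product of non-abelian simple groups which maps onto all pairs of factors is the whole product. So $D_s$ maps onto $\prod_{\fl\mid\ell}\PSL_2(\F_\fl)$. For $\ell\ge5$ unramified in $F$, no proper closed subgroup of $\prod_{\fl\mid\ell}\SL_2(\sO_\fl)$ has this property \cite[Section~2]{Ri1}.
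\end{proof}

\begin{lem}\label{lem:open}
The group $D_s$ is open in $\hat B^1$.
\end{lem}
\begin{proof}
Let $\ell\ge7$ be unramified in $F$ and as in Lemma \ref{lem:large}. By Dickson's classification, no $\PSL_2(\F_\fl)$ with $\fl\mid\ell$ is a subquotient of $\prod_{\ell'\ne\ell}(\sO_B\otimes\Z_{\ell'})^1$. The intersection of $D_s$ with the factor at $\ell$ is normal in $D_{s,\ell}$, and the quotient is a subquotient of that product. So this intersection maps onto $\prod_{\fl\mid\ell}\PSL_2(\F_\fl)$, and as above it is all of $(\sO_B\otimes\Z_\ell)^1$. For the finitely many other primes we apply Lemma \ref{lem:ladic} and Remark \ref{rmk:product}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Fix one prime $\lambda\mid\ell$. By Faltings' lemma (\cite{Fa}, \cite[Section~3]{De2}), the semisimple two-dimensional $L_\lambda$-representations of $G_k$ which are unramified outside $S$ and $\ell$ are determined by their Frobenius traces at a fixed finite set of places. By Properties \ref{eig}(a), each $P_v$ has only finitely many possible values. So the general Selmer sections give rise to only finitely many families $(P_v)$, where $v\notin S$, $v\nmid\ell$. In view of Lemma \ref{lem:open}, it remains to see that two such sections $s,s'$ with the same family satisfy $\vol(D_s)=\vol(D_{s'})$.

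At every prime $\lambda$ their representations are absolutely irreducible and have the same character, so they are isomorphic. Hence $r'_\fl=g_\fl r_\fl g_\fl^{-1}$ for an $L_\lambda$-point $g_\fl$ of the adjoint group. It is unique, by Zariski density, and so it is rational over $F_\fl$. Thus $D_{s'}$ is the conjugate of $D_s$ by $(g_\fl)$. Both groups are products of an open subgroup at finitely many primes and of the groups $\SL_2(\sO_\fl)$ at the others. As conjugation by $g_\fl$ preserves the Haar measure of $B^1_\fl$, their volumes are equal.
\end{proof}

\section{The existence of the fixed point and the packets}\label{sec:m}

For a compact open subgroup $K\subset\hat B^\times$, let $M_K$ be the canonical model over $F$ of the Shimura curve
$$M_K(\C)=B^\times\backslash(\C\setminus\R)\times\hat B^\times/K .$$
It is projective. Its complex components are the quotients of $\fh$ by the groups $B^\times_+\cap gKg^{-1}$, where $g\in\hat B^\times$ and $B^\times_+$ is the stabilizer of $\fh$. We say that $M_K$ has {\it no elliptic points} if these groups, modulo their centres, act freely. This holds for all sufficiently small $K$.

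\begin{thm}\label{thm:main}
Assume that $M_{K_0}$ has no elliptic points, and let $k$ be a finite extension of $F$. There is a constant $C=C(B,K_0,k)$ with the following property. Let $K\subset K_0$ be an open subgroup, and let $X$ be a geometrically connected component of $M_K\otimes_Fk$ of genus $>C$. Then every Selmer section of $X$ comes from a $k$-rational CM point.

Consequently, by Theorem \ref{thm:local}, the map from $X(k)$ to the set of conjugacy classes of sections of $\pi_1(X)\to G_k$ is bijective.
\end{thm}

Let $X_0$ be a geometrically connected component of $M_{K_0}\otimes k$. As there are no elliptic points, the tower above $M_{K_0}$ is a pro-\'etale torsor under the quotient of $K_0$ by the closure of $F^\times\cap K_0$. It defines a homomorphism $r:\pi_1(X_0)\to\hat B^\times/\hat F^\times$. For a section $s$ of $X_0$, let $D_s\subset\hat B^1$ be the closed subgroup generated by the commutators of elements of $r(s(G_k))$.

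\begin{prop}\label{prop:quat}
There is $\delta>0$ such that every Selmer section $s$ of $X_0$ either comes from a CM point or satisfies $\vol(D_s)\ge\delta$.
\end{prop}
\begin{proof}
After conjugating $K_0$, we may assume that $X_0(\C)$ is the image of $\fh\times\{1\}$. Let $X_1$ be the component of the unitary curve $M'$ which is the image of $\fh\times\{1\}$. An element of $G'(\Q)\cap K'$ has multiplier $1$. Its determinant is a root of unity congruent to $1$ modulo $N$, so it is $1$. Hence $X_1(\C)$ is the quotient of $\fh$ by
$$\Gamma=\{b\in\sO_B^1: b\equiv1\bmod N\}.$$
We choose $N$ so that $\Gamma\subset K_0$. We obtain a finite \'etale covering $X_1\to X_0$. It is defined over a finite extension $k_1$ of $k$, which we take large enough for section \ref{sec:r}.

There are now two homomorphisms $\pi_1(X_1)\to\hat B^\times/\hat F^\times$. One comes from $r$, and the other from the unitary tower. On the geometric fundamental group both are induced by the inclusion of $\Gamma$ in $\hat B^\times$. So they agree on a normal subgroup whose image has trivial centralizer, and therefore they are equal.

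By Lemma \ref{lem:compact}(a) there is a finite extension $k_2/k_1$, independent of $s$, over which $s$ lifts to a Selmer section $s_1$ of $X_1$. If $s_1$ is special, then $s$ comes from a CM point by Theorem \ref{thm:special} and Corollary \ref{cor:descent}. If $s_1$ is general, then $D_s$ contains a conjugate of $D_{s_1}$, and we apply Theorem \ref{thm:general} to $X_1$ over $k_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $\delta$ which works in Proposition \ref{prop:quat} for each of the finitely many $X_0$. The curve $X$ is an \'etale covering of one of them. Let $s$ be a Selmer section of $X$, with image $s_0$ on $X_0$. If $s_0$ comes from a CM point, then so does $s$, by Corollary \ref{cor:descent}.

Otherwise $\vol(D_{s_0})\ge\delta$. Since $s_0$ lifts to level $K$, the group $r(s_0(G_k))$ lies in the image of a conjugate of $K$. So $D_{s_0}$ lies in a conjugate of $K\cap\hat B^1$, and
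\begin{equation}\label{eq:index}
[K_0\cap\hat B^1:K\cap\hat B^1]\le\vol(K_0\cap\hat B^1)/\delta .
\end{equation}
For a suitable $g$, the curve $X(\C)$ is dominated by $(B^1\cap gKg^{-1})\backslash\fh$. This is a covering of $(B^1\cap gK_0g^{-1})\backslash\fh$, \'etale and of degree at most the index \eqref{eq:index}. The latter curves are finite in number up to isomorphism, because $B_+^\times\backslash\hat B^\times/K_0$ is finite. So the genus of $X$ is bounded in terms of $B$, $K_0$ and $k$.

For the last assertion, recall that the map from points to sections is injective \cite[Theorem~5.1]{EH}.
\end{proof}

\begin{cor}\label{cor:packets}
Let $X$ be as in Theorem \ref{thm:main}. Let $U$ be a curve over $k$, with smooth compactification $W$, which has a non-constant $k$-morphism to $X$. Then Conjecture \ref{conj:SC} holds for $U$. Thus the set of conjugacy classes of sections of $U$ is
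$$U(k)\ \sqcup\bigsqcup_{x\in(W\setminus U)(k)}\sP_x .$$
\end{cor}
\begin{proof}
Let $s$ be a section of $U$, and let $Y$ be the compactification of a neighbourhood of $s$. Then $Y$ has genus $\ge2$, and $s$ induces a section of $Y$. It is a Selmer section by Theorem \ref{thm:local}, and its image on $X$ is geometric. By Corollary \ref{cor:descent} it comes from a point of $Y(k)$. These points are unique, hence compatible, and they define a $k$-point of $W(U_s)$.
\end{proof}

In particular the extension conjecture of Esnault and Hai \cite[Conjecture~7.6]{EH} holds for these curves, by \cite[Lemma~7.5]{EH}.

\section{Examples, and remarks towards the remaining cases}\label{sec:e}

We first check that Theorem \ref{thm:main} applies to curves which have rational points.

\begin{lem}\label{lem:points}
Let $M_{K_0}$ have no elliptic points, and let $x$ be a CM point of it. There are a number field $k_0$ and open subgroups $K_n\subset K_0$ such that $x$ lifts to a $k_0$-point of a geometrically connected component $X_n$ of $M_{K_n}\otimes k_0$, and the genus of $X_n$ tends to infinity.
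\end{lem}
\begin{proof}
After conjugating $K_0$, we have $x=[z,1]$, where $z\in\fh$ is fixed by a totally imaginary quadratic extension $E\subset B$ of $F$. Let $K(n)$ be a decreasing sequence of open normal subgroups of $K_0$ with trivial intersection, and set $K_n=(\hat E^\times\cap K_0)K(n)$. Then $\hat E^\times\cap K_n=\hat E^\times\cap K_0$. By Shimura's reciprocity law, the points $[z,1]\in M_{K_n}$ are all rational over one class field $k_0$ of $E$. Let $X_n$ be the component which contains $[z,1]$.

The commutators of $B^\times_+\cap K_n$ lie in $K(n)$. If the genus of $X_n$ were bounded, the images of these groups in $B^\times/F^\times$ would be constant for large $n$, hence abelian. This is absurd.
\end{proof}

\begin{rmk}
Let $F=\Q$ and let $B$ have discriminant $26$. As $13\equiv1\bmod12$, the curve of maximal level has no elliptic points. So over any number field, all Shimura curves of large genus attached to $B$ satisfy the section conjecture. This includes $X_0^{26}(p)$ for all large $p$.

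Take $k=\Q(\sqrt{-11})$. It has class number one, and $2$ and $13$ are inert in it. If $p$ splits in $k$, then $X_0^{26}(p)$ has $k$-rational Heegner points. The factors of its Jacobian belong to newforms of level $26$ or $26p$, and they are absolutely simple \cite{Ri2}. For each of these forms the $L$-function over $k$ has sign $-1$. So according to the conjecture of Birch and Swinnerton-Dyer, the Jacobian has no non-zero quotient of rank zero over $k$, and Stoll's criterion does not apply to the curve.
\end{rmk}

The correspondences of Bogomolov and Tschinkel carry the result over to curves which vary in moduli.

\begin{cor}\label{cor:hyper}
Let $Y$ be a hyperelliptic curve of genus $\ge2$ over a number field. There is a number field $k_0$ such that, for every finite extension $k$ of $k_0$, the curve $Y_k$ has a geometrically connected finite \'etale covering which has a $k$-rational point and satisfies the section conjecture.
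\end{cor}
\begin{proof}
Over $\bar\Q$, some \'etale covering of $Y$ dominates the curve $y^2=x^6-1$ \cite{BT}. The function $x^6$ makes this curve an \'etale covering of the orbifold of signature $(2,6,6)$. The corresponding triangle group is commensurable with $\sO_B^1$ for the quaternion algebra $B$ of discriminant $6$ over $\Q$ \cite{Tak}. So some \'etale covering $Y'$ of $Y$ dominates a component $X_0$ of a Shimura curve without elliptic points.

Choose a point $y'$ of $Y'$ above a CM point of $X_0$, and take $X_n$ and $k_0$ as in Lemma \ref{lem:points}. Enlarge $k_0$ so that all these data are defined over it. Then $y'$ lifts to a $k_0$-point of a component of $Y'\times_{X_0}X_n$. This component is \'etale over $Y$ and dominates $X_n$. Given $k$, Corollary \ref{cor:packets} applies to it for large $n$.
\end{proof}

\begin{rmk}
We have not computed the constant $C$. Its dependence on $k$ cannot be avoided in the statement on CM points, since every curve acquires non-CM points over a finite extension.

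The projectivity of $M_{K_0}$ and the absence of elliptic points ensure that the representations of all Selmer sections are unramified outside one finite set. For this reason the proof does not apply to the classical modular curves.
\end{rmk}

\begin{rmk}
Proposition \ref{prop:quat} holds at every level without elliptic points. It shows that a counterexample to the section conjecture on such a curve would have open group $D_s$, as a non-CM rational point does. We exclude these sections at large level, but we do not show that they are geometric. That would require constructing an abelian variety from a compatible system with large image over an arbitrary number field.
\end{rmk}

\begin{thebibliography}{PVZ}

\bibitem[BG]{BG} G. Baldi, G. Grossi, {\it Finite descent obstruction for Hilbert modular varieties}, arXiv:1910.12303.

\bibitem[BS]{BS} L. A. Betts, J. Stix, {\it Galois sections and $p$-adic period mappings}, Ann. of Math. {\bf 201} (2025).

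\bibitem[Bo]{Bo} F. Bogomolov, {\it Sur l'alg\'ebricit\'e des repr\'esentations $l$-adiques}, C. R. Acad. Sci. Paris {\bf 290} (1980), 701--703.

\bibitem[BT]{BT} F. Bogomolov, Yu. Tschinkel, {\it Unramified correspondences}, Contemp. Math. {\bf 300} (2002), 17--25.

\bibitem[Ca]{Ca} H. Carayol, {\it Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. {\bf 59} (1986), 151--230.

\bibitem[De1]{De1} P. Deligne, {\it Travaux de Shimura}, S\'eminaire Bourbaki, expos\'e 389 (1971).

\bibitem[De2]{De2} P. Deligne, {\it Preuve des conjectures de Tate et de Shafarevitch}, S\'eminaire Bourbaki, expos\'e 616 (1983).

\bibitem[EH]{EH} H. Esnault, P. H. Hai, {\it Packets in Grothendieck's section conjecture}, Adv. Math. {\bf 218} (2008), 395--416.

\bibitem[Fa]{Fa} G. Faltings, {\it Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. {\bf 73} (1983), 349--366.

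\bibitem[Gr]{Gr} A. Grothendieck, {\it Brief an G. Faltings} (1983), in: Geometric Galois Actions 1, London Math. Soc. Lecture Note Ser. {\bf 242} (1997), 49--58.

\bibitem[HV]{HV} D. Helm, J. F. Voloch, {\it Finite descent obstruction on curves and modularity}, Bull. London Math. Soc. {\bf 43} (2011), 805--810.

\bibitem[Ho]{Ho} Y. Hoshi, {\it Conditional results on the birational section conjecture over small number fields}, in: Automorphic Forms and Galois Representations 2, Cambridge Univ. Press, 2014.

\bibitem[Ko]{Ko} R. Kottwitz, {\it Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. {\bf 5} (1992), 373--444.

\bibitem[LV]{LV} B. Lawrence, A. Venkatesh, {\it Diophantine problems and $p$-adic period mappings}, Invent. Math. {\bf 221} (2020), 893--999.

\bibitem[OA]{OA} OpenAI, {\it The $p$-adic section conjecture}, preprint, September 24, 2026, \url{github.com/openai/math}.

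\bibitem[PVZ]{PVZ} S. Patrikis, J. F. Voloch, Yu. Zarhin, {\it Anabelian geometry and descent obstructions on moduli spaces}, Algebra Number Theory {\bf 10} (2016), 1191--1219.

\bibitem[Po]{Po} W. Porowski, {\it Families of curves separating points}, arXiv:2607.27746.

\bibitem[Ra]{Ra} M. Raynaud, {\it Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France {\bf 102} (1974), 241--280.

\bibitem[Ri1]{Ri1} K. Ribet, {\it On $l$-adic representations attached to modular forms}, Invent. Math. {\bf 28} (1975), 245--275.

\bibitem[Ri2]{Ri2} K. Ribet, {\it Endomorphisms of semi-stable abelian varieties over number fields}, Ann. of Math. {\bf 101} (1975), 555--562.

\bibitem[Ri3]{Ri3} K. Ribet, {\it Galois action on division points of abelian varieties with real multiplications}, Amer. J. Math. {\bf 98} (1976), 751--804.

\bibitem[Se1]{Se1} J.-P. Serre, {\it Abelian $l$-adic representations and elliptic curves}, Benjamin, 1968.

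\bibitem[Se2]{Se2} J.-P. Serre, {\it Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. {\bf 15} (1972), 259--331.

\bibitem[Se3]{Se3} J.-P. Serre, {\it Groupes alg\'ebriques associ\'es aux modules de Hodge--Tate}, Ast\'erisque {\bf 65} (1979), 155--188.

\bibitem[Ste1]{Ste1} B. Steklov, {\it Fermat's Last Theorem for Selmer sections}, arXiv:2602.17746.

\bibitem[Ste2]{Ste2} B. Steklov, {\it A $\GL_2$-characterization of the birational section conjecture over $\Q$}, arXiv:2612.15698.

\bibitem[Sti1]{Sti1} J. Stix, {\it Rational points and arithmetic of fundamental groups}, Lecture Notes in Math. {\bf 2054}, Springer, 2013.

\bibitem[Sti2]{Sti2} J. Stix, {\it On the birational section conjecture with local conditions}, Invent. Math. {\bf 199} (2015), 239--265.

\bibitem[Sto]{Sto} M. Stoll, {\it Finite descent obstructions and rational points on curves}, Algebra Number Theory {\bf 1} (2007), 349--391.

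\bibitem[Tak]{Tak} K. Takeuchi, {\it Commensurability classes of arithmetic triangle groups}, J. Fac. Sci. Univ. Tokyo {\bf 24} (1977), 201--212.

\bibitem[Ta1]{Ta1} J. Tate, {\it Endomorphisms of abelian varieties over finite fields}, Invent. Math. {\bf 2} (1966), 134--144.

\bibitem[Ta2]{Ta2} J. Tate, {\it $p$-divisible groups}, in: Proceedings of a Conference on Local Fields, Springer, 1967, 158--183.

\bibitem[WM]{WM} W. Waterhouse, J. Milne, {\it Abelian varieties over finite fields}, Proc. Sympos. Pure Math. {\bf 20} (1971), 53--64.

\bibitem[Zh]{Zh} Z.-P. Zhou, {\it The section conjecture for projective Fermat curves over the rational numbers}, arXiv:2612.37200.

\end{thebibliography}

\end{document}
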